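\documentclass[3p]{elsarticle}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\def\P{\mathcal{P}}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}

\begin{document}

\begin{frontmatter}

\title{Weak curvature tensors and the classification of isoparametric submanifolds in Hilbert space}
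\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete, full and irreducible isoparametric submanifold of codimension at least two in an infinite-dimensional separable Hilbert space is a principal orbit of the isotropy representation of an affine Kac--Moody symmetric space. The double commutators of the shape operators of a focal manifold define weak curvature tensors, that is, elements of the space $\P(\h)$ known from Lorentzian holonomy theory. The description of this space turns the shape operators into representations of simple Lie algebras of real rank two. These representations are then glued into a loop algebra.
\end{abstract}

\end{frontmatter}

\section{Introduction}

A compact, full and irreducible isoparametric submanifold of codimension at least three in a Euclidean space is homogeneous by Thorbergsson's theorem \cite{Th}. By Dadok's theorem \cite{Da} it is then a principal orbit of the isotropy representation of a symmetric space. Terng \cite{Te1} extended the theory of isoparametric submanifolds to Hilbert spaces. The known irreducible infinite-dimensional examples of codimension at least two are orbits of certain groups of gauge transformations \cite{Te2}. These actions are the isotropy representations of affine Kac--Moody symmetric spaces, and it has been conjectured that there are no other examples; see \cite{HPTT,He,GH}.

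Heintze and Liu \cite{HL2} proved that such a submanifold is homogeneous. Gorodski and Heintze \cite{GH} showed that it is determined by the second fundamental form and its covariant derivative at one point. These theorems do not say which submanifolds exist. Partial results for particular Dynkin diagrams are contained in \cite{We}. For submanifolds lifted from an irreducible compact symmetric space the answer follows from \cite{Ch,GH,Ko}. To my knowledge the general case has remained open. In this paper the conjecture is proved (Theorem \ref{main}).

The tool comes from Lorentzian geometry. For a subalgebra $\h\subset\so(n)$, the space of weak curvature tensors is
$$\P(\h)=\{P:\Real^n\to\h\ \text{linear}\mid \langle P(\zeta)\xi,\eta\rangle+\langle P(\xi)\eta,\zeta\rangle+\langle P(\eta)\zeta,\xi\rangle=0\}.$$
Galaev \cite{Ga} computed these spaces for all irreducible Riemannian holonomy algebras, the unitary ones having been treated by Leistner \cite{Le}. For a symmetric space of higher rank, $\P(\h)$ consists only of contractions of the curvature tensor with a vector. We observe that the Jacobi identity for the shape operators $S_\xi$ of a focal manifold is exactly the identity defining $\P(\h)$. Consequently $[[S_\xi,S_\eta],S_\zeta]$ depends only on the Lie triple product $[[\xi,\eta],\zeta]$ of the slice. In Section \ref{secS} we deduce a criterion for the rescaled shape operators to form a Lie algebra representation. In Section \ref{secLie} these representations are assembled into one graded Lie algebra, and in Section \ref{secproof} it is identified with a loop algebra.

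Several ideas are borrowed. Algebraic curvature tensors were first built from commutators of shape operators by Olmos \cite{Ol}. Shape operators were compared with Lie triple products, by means of Simons' theorem, in \cite{OR}. A symmetric space was constructed directly from a polar representation in \cite{EH}. The reduction to data of rank two is modelled on the theory of buildings \cite{Ti}.

\section{Preliminaries: focal manifolds and weak curvature tensors}\label{secprel}

Let $V$ be an infinite-dimensional separable Hilbert space. A submanifold $M\subset V$ of finite codimension $\ell$ is {\it proper Fredholm} if its normal exponential map is proper and Fredholm on each normal disc bundle of finite radius. Then $M$ is closed and its shape operators $A_\xi$ are compact. It is {\it isoparametric} if, in addition, its normal bundle is globally flat and the shape operators of a parallel normal field at any two points are orthogonally equivalent. It is {\it full} if it lies in no proper closed affine subspace, and {\it irreducible} if it is not an extrinsic product.

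From now on $M$ is a complete, connected, full and irreducible isoparametric submanifold with $\ell\geq2$. The following facts are taken from \cite{Te1,HL1,HL2}; see also \cite{GH}.

Fix $x\in M$ and put $T=T_xM$, $\fa=\nu_xM$, $\N=x+\fa$. The focal points in $\N$ form a locally finite union of hyperplanes. These are the mirrors of an irreducible affine Weyl group $W$. For an affine function $\beta$ on $\N$ with linear part $\dot\beta$ and $\beta(x)\neq0$, let
$$E(\beta)=\{Y\in T\mid -\beta(x)A_HY=\dot\beta(H)Y\ \text{ for all }H\in\fa\}.$$
The space $T$ is the closed orthogonal sum of the distinct $E(\beta)$. For non-constant $\beta$, the space $E(\beta)$ is non-zero exactly when $\beta=0$ is a focal hyperplane. Its dimension is then finite and $W$-invariant, and it extends to a distribution whose leaves are round spheres, the {\it curvature spheres}.

The point $x$ lies in an open simplex, the alcove, whose walls we index by $I=\{1,\dots,\ell+1\}$. Let $E_i$ be the space belonging to the $i$-th wall. Two indices are {\it neighbours} if their walls are not orthogonal. The resulting graph is connected. It is either a tree, or a cycle in which neighbouring walls meet at the angle $\pi/3$.

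For $J\subset I$ with $|J|\leq2$, choose a point $v_J$ in the open face of the alcove cut out by the walls in $J$, with $v_\emptyset=x$. We write $i$ for $\{i\}$. Let $\fa^J\subset\fa$ be spanned by the normals of these walls. Let $T^J$ be the sum of the $E(\beta)$ with $\beta(v_J)=0$, and put
$$T_J=T\ominus T^J,\qquad \p^J=\fa^J\oplus T^J.$$
The parallel normal field with value $v_J-x$ defines a submersion of $M$ onto a proper Fredholm submanifold $F_J$. At $v_J$ its tangent space is $T_J$ and its normal space is $\fa\oplus T^J$. The fibre through $x$, called the {\it slice}, is a compact isoparametric submanifold of $x+\p^J$. Let $S^J_\xi$ be minus the shape operator of $F_J$ at $v_J$. If $\beta(v_J)\neq0$, then $E(\beta)$ consists of the vectors $Y\in T_J$ with
\begin{equation}\label{weight}
\beta(v_J)S^J_HY=\dot\beta(H)Y,\qquad H\in\fa.
\end{equation}

The objects $v_J$, $T_J$ and $S^J$ are the same for all points $y$ of the slice. By \eqref{weight} at $y$, the operators $S^J_\xi$ with $\xi\in\nu_yM$ commute, and their spectra are unchanged by parallel transport of $\xi$ along the slice. The spaces $\nu_yM$ cover $\fa\oplus T^J$ and contain $\fa\ominus\fa^J$. Hence $S^J_H$ commutes with every $S^J_\xi$ if $H\in\fa\ominus\fa^J$.

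Let $J\subset J'$ and $\xi\in\fa\oplus T^J$. Since $S^J_\xi$ commutes with $S^J_{v_{J'}-v_J}$, it preserves $T_{J'}$ and $T^{J'}\ominus T^J$. On the second space it is minus the shape operator of the fibre of $F_J\to F_{J'}$. A normal field of $F_J$ along a curve is also normal to $F_{J'}$ along the image curve. Differentiating it gives the tube formula
\begin{equation}\label{tube}
S^J_\xi=S^{J'}_\xi\big(1+S^J_{v_{J'}-v_J}\big)\quad\text{on }T_{J'}.
\end{equation}

We use two results of Heintze and Liu \cite{HL1,HL2}.
\begin{itemize}
\item[(H1)] The submanifold $M$ and its slices are extrinsically homogeneous.
\item[(H2)] The points that can be joined to $x$ by a finite chain of curvature spheres are dense in $M$.
\end{itemize}
In (H2) it is enough to use the spheres of the distributions $E_i$, $i\in I$. Indeed, the antipodal map of the $E_i$-spheres sends the spheres of a focal hyperplane to those of its mirror image in the $i$-th wall, and each focal hyperplane is $W$-conjugate to a wall.

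Finally, we recall the result on weak curvature tensors. Let $\g=\fk\oplus\p$ be the Cartan decomposition of a simple real Lie algebra of real rank at least two. Then $\fk\subset\so(\p)$ is a symmetric Berger algebra, and
\begin{equation}\label{Gal}
\P(\fk)=\{\zeta\mapsto[\zeta,v]\mid v\in\p\}
\end{equation}
by \cite[Table 1 and Section 4]{Ga}. Another proof is given in \cite[Lemma 3]{Ni}.

\section{Main result}

\begin{example}\label{ex}\rm
Let $U$ be a compact, simply connected, semisimple Lie group. Equip its Lie algebra $\fu$ with a negative multiple of the Killing form. Let $U_0,U_1$ be the fixed groups of two involutions $\rho_0,\rho_1$ of $U$. The group
$$\G=\{g\in H^1([0,1],U)\mid g(0)\in U_0,\ g(1)\in U_1\}$$
is connected. It acts on $L^2([0,1],\fu)$ by
$$g\cdot u=gug^{-1}-g'g^{-1}.$$
This action is isometric, proper and Fredholm. Its orbits are closed submanifolds, and the principal ones are isoparametric \cite{Te1,Te2}. The orbits are the preimages, under the parallel transport map $L^2([0,1],\fu)\to U$, of the orbits of the Hermann action of $U_0\times U_1$ on $U$. These actions of $\G$ are the isotropy representations of the affine Kac--Moody symmetric spaces, restricted to a horosphere \cite{HPTT,He}.
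\end{example}

\begin{theorem}\label{main}
Let $M$ be a complete, connected, full and irreducible isoparametric submanifold of codimension at least two in an infinite-dimensional separable Hilbert space. Then $M$ is congruent to a principal orbit of one of the actions of Example \ref{ex}. The group $U$ can be taken to be simple or a product of two isomorphic simple groups.
\end{theorem}

The restriction on the codimension is necessary, since inhomogeneous isoparametric hypersurfaces of spheres lift to Hilbert space \cite{TT}.

The principal orbits of a polar action are isoparametric, and the other orbits are their parallel and focal manifolds \cite{Te1}. This gives the analogue of Dadok's theorem.

\begin{corollary}
Let a connected Hilbert Lie group act on $V$ by a polar, proper Fredholm, isometric action. Suppose that a principal orbit is full, irreducible and of codimension at least two. Then the action is orbit equivalent to one from Example \ref{ex}.
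\end{corollary}

\section{The shape operators and the space $\P(\fk)$}\label{secS}

In this section $\g=\fk\oplus\p$ is a simple real Lie algebra of real rank two with Cartan involution $\theta$. We let $K\subset SO(\p)$ be the connected group with Lie algebra $\fk$. We consider a linear map $\xi\mapsto S_\xi$ from $\p$ to the compact self-adjoint operators on a separable Hilbert space $T$, with the following properties:
\begin{itemize}
\item[(A)] $[S_\xi,S_\eta]=0$ whenever $[\xi,\eta]=0$;
\item[(B)] the spectrum of $S_{k\xi}$ is independent of $k\in K$.
\end{itemize}

\begin{proposition}\label{propB}
There are operator-valued linear maps $\varphi$ on $\fk$ and $B$ on $\p$ such that
$$[S_\xi,S_\eta]=\varphi([\xi,\eta]),\qquad [[S_\xi,S_\eta],S_\zeta]=B_{[[\xi,\eta],\zeta]}.$$
\end{proposition}

{\it Proof.} Fix $Y,Y'\in T$ and define $R\in\so(\p)$ by $\langle R\xi,\eta\rangle=\langle[S_\xi,S_\eta]Y,Y'\rangle$. The normal space of $K\xi$ at $\xi$ is the centralizer of $\xi$ in $\p$. By (A), $R$ is tangent to all $K$-orbits. So $R$ lies in the Lie algebra of the group of all orthogonal maps preserving each $K$-orbit. This group is irreducible and not transitive on the sphere. By Simons' theorem \cite{Si}, its Lie algebra annihilates the curvature tensor $[[\cdot,\cdot],\cdot]$. Derivations of this Lie triple system are inner, so $R\in\fk$. Thus $\langle R\xi,\eta\rangle$ is a linear function of $[\xi,\eta]$. Since $\fk=[\p,\p]$, this defines $\varphi$.

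Now define $P$ by
$$\langle P(\zeta)\xi,\eta\rangle=\langle[[S_\xi,S_\eta],S_\zeta]Y,Y'\rangle.$$
The right-hand side is linear in $[\xi,\eta]$, so $P(\zeta)\in\fk$. The Jacobi identity for the operators says that $P\in\P(\fk)$. By \eqref{Gal} there is $v\in\p$ with
$$\langle P(\zeta)\xi,\eta\rangle=\langle[[\zeta,v],\xi],\eta\rangle=\langle v,[[\xi,\eta],\zeta]\rangle.$$
Hence each linear relation between triple products holds also for the double commutators. Since the triple products span $\p$, this defines $B$. \qed

\medskip
The next definition applies to any semisimple $\g'=[\p',\p']\oplus\p'$ and any linear map $S$ from $\p'$ to bounded self-adjoint operators. A vector $Y$ has {\it level} $c>0$ for $(S,\g')$ if $\xi\mapsto cS_\xi$ extends to a representation of $\g'$ on the closed $S(\p')$-invariant subspace generated by $Y$.

The vectors of level $c$ form the common kernel $T(c)$ of a two-sided ideal of the algebra generated by $S(\p')$. So $T(c)$ is closed, and it is invariant under $S(\p')$ and under every operator commuting with $S(\p')$. Moreover,
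\begin{equation}\label{orth}
S(\p')\,T(c)\perp T(c')\quad\text{if }c\neq c'.
\end{equation}
Indeed, the orthogonal projection onto $T(c')$ commutes with $S(\p')$, so it maps $T(c)$ into $T(c)\cap T(c')$. On this intersection the double commutators give $c^{-2}S=c'^{-2}S$, that is, $S=0$.

Fix a Cartan subspace $\fa\subset\p$ with simple restricted roots $\alpha_1,\alpha_2$. Let $\g^i$ be the simple subalgebra of real rank one generated by $\g_{\alpha_i}$ and $\g_{-\alpha_i}$.

\begin{proposition}\label{proplevel}
If a common eigenvector $Y$ of $S(\fa)$ has level $c$ for $(S,\g^1)$ and for $(S,\g^2)$, then it has level $c$ for $(S,\g)$.
\end{proposition}

{\it Proof.} For a positive root $\alpha$ and $X\in\g_\alpha$, write $\eta=X-\theta X\in\p_\alpha$ and $k_\eta=X+\theta X\in\fk_\alpha$. We also put $\p_{-\alpha}=\p_\alpha$ and $\fk_{-\alpha}=\fk_\alpha$. Let $H_\alpha\in\fa$ be dual to $\alpha$.

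We first note a consequence of (B). Let $T'$ be a closed $S(\p)$-invariant subspace and $\chi$ a real polynomial. Then
\begin{equation}\label{iso}
\chi(S_H)|_{T'}=0\quad\Longrightarrow\quad\chi(S_{kH})|_{T'}=0\ \text{ for all }k\in K,
\end{equation}
because the norm of $\chi(S_{kH})|_{T'}$ is continuous in $k$ and takes only countably many values.

{\it Step 1: weight components.} Let $T_n$, $n\in\fa^*$, be the common eigenspaces of $S(\fa)$, with orthogonal projections $\Pi_n$. A bounded operator $C$ is determined by its components $C^{(\mu)}=\sum_n\Pi_{n+\mu}C\,\Pi_n$, which are bounded. For $\eta\in\p_\alpha$ and $H\in\fa$, Proposition \ref{propB} gives
$$[S_H,S_\eta]=\alpha(H)\varphi(k_\eta),\qquad [S_H,[S_H,S_\eta]]=\alpha(H)^2B_\eta.$$
Hence $S_\eta$, $\varphi(k_\eta)$ and $B_\eta$ have components only in the weights $\tau\alpha$, $\tau\in\Real$. Writing $S^\tau_\eta=S_\eta^{(\tau\alpha)}$, we have
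\begin{equation}\label{comp}
\varphi(k_\eta)^{(\tau\alpha)}=\tau S^\tau_\eta,\qquad B_\eta^{(\tau\alpha)}=\tau^2S^\tau_\eta.
\end{equation}

{\it Step 2: $[S^\tau_\eta,S^{\tau'}_{\eta'}]=0$ if $|\tau|\neq|\tau'|$.} Let $\eta\in\p_\alpha$ and $\eta'\in\p_\beta$. Suppose first that $\alpha$ and $\beta$ are not proportional. Then $[S^\tau_\eta,S^{\tau'}_{\eta'}]$ is the component of $\varphi([\eta,\eta'])$ of weight $\tau\alpha+\tau'\beta$. Since $[\eta,\eta']\in\fk_{\alpha+\beta}\oplus\fk_{\alpha-\beta}$, this component vanishes unless $\tau=\pm\tau'$. The same comparison and \eqref{comp} show:
\begin{itemize}
\item[($*$)] if $k_\zeta$ is one of the two components of $[\eta,\eta']$ and $\tau\neq0$, then $S^\tau_\zeta$ is a multiple of one of the commutators $[S^{\pm\tau}_\eta,S^{\pm\tau}_{\eta'}]$.
\end{itemize}

For proportional roots we use the following fact. For each root $\lambda$, the space $\fk_\lambda$ is spanned by the $\fk_\lambda$-components of the brackets $[\p_\gamma,\p_{\gamma'}]$ with $\gamma,\gamma'$ not proportional to $\lambda$. To see this, let $k=X+\theta X$, $X\in\g_\lambda$, be orthogonal to all these brackets. Then $[k,\p_\gamma]=0$ for all $\gamma$ not proportional to $\lambda$. Comparing root components, we see that $X$ and $\theta X$ commute with $\g_\gamma$. So does $[X,\theta X]$, which is a non-zero multiple of $H_\lambda$ if $X\neq0$. Some such $\gamma$ is not orthogonal to $\lambda$, and therefore $X=0$.

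Now let $\alpha$ and $\beta$ be proportional. We may assume $\tau\neq0$. By this fact and ($*$), $S^\tau_\eta$ is a combination of commutators of operators $S^{\pm\tau}_\mu$ belonging to roots not proportional to $\beta$. All of these commute with $S^{\tau'}_{\eta'}$ by the first case.

{\it Step 3: $S^0_\eta=0$.} Let $n\neq0$ and choose $H$ with $n(H)\alpha(H)\neq0$. The eigenvalue $n(H)$ of $S_H$ is isolated. By (B) it does not move when $H$ is replaced by $\exp(s\ad k_\eta)H$. First order perturbation theory gives $\Pi_nS_\eta\Pi_n=0$. Thus the range of $S^0_\eta$ lies in $T_0$.

For $\tau\neq0$, the operator $S^\tau_{\eta'}S^0_\eta=S^0_\eta S^\tau_{\eta'}$ takes values both in $T_0$ and in a space of non-zero weight, so it vanishes. The closed span of the ranges of all $S^0_\eta$ is therefore $S(\p)$-invariant, and $S(\fa)$ vanishes on it. By \eqref{iso} and $K\fa=\p$, all $S_\xi$ vanish on it. Hence $(S^0_\eta)^2=0$, and $S^0_\eta=0$ since it is self-adjoint.

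{\it Step 4: a subspace of level $c$.} Put $t=1/c$. Let $T'$ be the common kernel of all $S^\tau_\eta$ with $|\tau|\neq t$. It is the closed sum of its intersections with the $T_n$, and $S_\eta=S^t_\eta+S^{-t}_\eta$ on it. By Step 2 it is $S(\p)$-invariant. Put $D=S-t^{-2}B$ on $T'$. By \eqref{comp}, $D_\eta=0$ for all $\eta\perp\fa$. We show that $D$ also vanishes on $\fa$.

Let $T''$ be the sum of those weight spaces of $T'$ whose weights lie in a given coset of $t$ times the root lattice. This subspace is invariant. It has finitely many weights, because the weights are bounded. Take $0\neq\eta\in\p_\alpha$ and $H\in\fa$ with $\alpha(H)\neq0$. Put $k=k_\eta$ and $r=t^{-2}\varphi(k)$, and let $\chi$ be the minimal polynomial of $S_H|_{T''}$. By \eqref{iso}, the operators
$$f(s)=e^{-sr}S_{\exp(s\ad k)H}\,e^{sr}$$
on $T''$ satisfy $\chi(f(s))=0$. We have $[r,S_\xi]=t^{-2}B_{[k,\xi]}$, $[k,H]=-\alpha(H)\eta$ and $D_\eta=0$. Therefore
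$$f(s)=S_H-\tfrac12s^2\alpha(H)D_{[k,\eta]}+O(s^3).$$
Here $[k,\eta]$ is a non-zero multiple of $H_\alpha$, and $B_{[k,\eta]}=[\varphi(k),S_\eta]=2t[S^t_\eta,S^{-t}_\eta]$ has weight zero. So $D_{[k,\eta]}$ commutes with $S_H$, and we get $\chi'(S_H)D_{[k,\eta]}=0$. The roots of $\chi$ are simple, hence $D_{H_\alpha}=0$.

Thus $B=t^2S$ on $T'$. By Proposition \ref{propB}, the maps $\xi\mapsto cS_\xi$ and $k\mapsto c^2\varphi(k)$ form a representation of $\g$ on $T'$.

{\it Step 5: $Y\in T'$.} The hypothesis gives $B_\eta Y=t^2S_\eta Y$ for $\eta\in\p\cap\g^i$. By \eqref{comp}, $S^\tau_\eta Y=0$ for $|\tau|\neq t$ whenever $\eta$ lies in $\p_{\alpha_i}$ or $\p_{2\alpha_i}$. For any other positive root $\lambda$ we have $\g_\lambda=\sum_i[\g_{\alpha_i},\g_{\lambda-\alpha_i}]$. Induction on the height, using ($*$) and Step 3, gives the same conclusion for $\eta\in\p_\lambda$. \qed

\section{Construction of the Lie algebra}\label{secLie}

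We return to the notation of Section \ref{secprel}. Let $J=\{i,j\}$ be a pair of neighbours. By (H1), the slice is a homogeneous irreducible isoparametric hypersurface of a sphere. By \cite{HsL}, $\p^J$ is the Cartan complement of a simple Lie algebra $\g^J=\fk^J\oplus\p^J$ of real rank two, and the slice is a principal orbit of the corresponding group $K^J$. We let $K^J$ act on $\N+T^J$, fixing $v_J+(\fa\ominus\fa^J)$ pointwise. It induces the normal parallel transport along the slice. Hence $S^J|_{\p^J}$ satisfies (A) and (B). The triple product on $\p^J$ may be multiplied by any positive constant.

The space $\fa^J$ is a Cartan subspace. We regard the roots of $\g^J$ as affine functions on $\N$ that vanish at $v_J$. The simple roots $\alpha_i,\alpha_j$ vanish on the walls $i,j$ and are positive at $x$. We identify $\n^J=\bigoplus_{\beta>0}\g^J_\beta$ with $T^J$ by $X\mapsto X-\theta X$.

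The subalgebra $\g^i$ generated by $\g^J_{\pm\alpha_i}$ has Cartan complement $\p^i=\fa^i\oplus E_i$. The fibre of $F_i\to F_J$ is the orbit $K^Jv_i$. Since $[Y+\theta Y,v_i]=-\beta(v_i)(Y-\theta Y)$ for $Y\in\g^J_\beta$, its shape operators are given by
\begin{equation}\label{slice}
\beta(v_i)S^i_\xi Y=[\xi,Y],\qquad \xi\in\p^i,\quad Y\in\g^J_\beta,\quad \beta>0,\quad\beta\notin\Real\alpha_i.
\end{equation}

\begin{lemma}\label{lemglue}
The triple products induced on $\p^i$ by two neighbours $j,k$ of $i$ differ by a positive factor.
\end{lemma}

{\it Proof.} Let $J=\{i,j\}$ and $J'=\{i,k\}$. Consider $T'=\bigoplus_{r\geq0}\g^{J'}_{\alpha_k+r\alpha_i}\subset T_J$. By \eqref{slice} and \eqref{tube}, the restriction of $S^J|_{\p^i}$ to $T'$ is a positive multiple of a faithful representation of the algebra $\g^i\subset\g^{J'}$. Proposition \ref{propB} for $\g^J$ then shows that each linear relation between $J$-triple products in $\p^i$ holds for the $J'$-triple products. So there is a linear map $\Theta:\p^i\to\p^i$ with
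$$[[\xi,\eta],\zeta]_{J'}=\Theta\,[[\xi,\eta],\zeta]_J.$$
Taking the inner product with $\zeta$ gives $\langle[[\xi,\eta],\zeta]_J,\Theta^t\zeta\rangle=0$ for all $\xi,\eta$. This means $[\zeta,\Theta^t\zeta]_J=0$. In real rank one, commuting elements of $\p^i$ are proportional, so $\Theta$ is a scalar. It is positive because both algebras are non-compact. \qed

\medskip
We now rescale the triple products so that they agree on every $\p^i$. This is clearly possible if the graph is a tree. If it is a cycle, all $\g^J$ have restricted root system $A_2$, and we give all $\dot\alpha_i$ the same length. From now on $\g^i$ and $\alpha_i$ depend only on $i$. The $\alpha_i$ form a basis of the space of affine functions on $\N$.

If $i\neq j$ are not neighbours, the slice is a product of two spheres. We put $\g^{\{i,j\}}=\g^i\oplus\g^j$. Formula \eqref{slice} remains true, with both sides equal to zero.

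In the rest of the paper $J$ denotes a two-element subset of $I$. Let $Q_+$ be the set of non-zero combinations of the $\alpha_i$ with non-negative integer coefficients.

\begin{lemma}\label{lemJ}
Let $\beta\in Q_+$, $\beta(v_J)>0$ and $Y\in E(\beta)$. Then $Y$ has level $\beta(v_J)$ for $(S^J,\g^J)$ if and only if it has level $\beta(v_i)$ for $(S^i,\g^i)$ for both $i\in J$. In this case the corresponding representations $\pi^J$ and $\pi^i$ satisfy $\pi^J(X)Y=\pi^i(X)Y$ for $X\in\g^i$. Moreover, $\pi^J(\g^J_\lambda)Y\subset E(\beta+\lambda)$ for $\lambda>0$.
\end{lemma}

{\it Proof.} The operator $1+S^i_{v_J-v_i}$ commutes with $S^i(\p^i)$. By \eqref{weight}, it is the scalar $\beta(v_J)/\beta(v_i)$ on the subspace generated from $Y$ by $S^i(\p^i)$. By \eqref{tube}, on this subspace
$$\beta(v_i)S^i_\xi=\beta(v_J)S^J_\xi,\qquad \xi\in\p^i.$$
The equivalence now follows from Proposition \ref{proplevel} if the two indices are neighbours. Otherwise it follows from $[S^J(\p^i),S^J(\p^j)]=0$.

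The vector $\pi^J(X)Y$, $X\in\g^J_\lambda$, satisfies \eqref{weight} for $\beta+\lambda$. For $H\in\fa^J$ this holds because $\pi^J$ is a representation. For $H\in\fa\ominus\fa^J$ it holds because $S^J_H$ commutes with $\pi^J$. \qed

\medskip
Let $\beta\in Q_+$. We say that $Y\in E(\beta)$ has {\it degree} $\beta$ if
\begin{itemize}
\item[(i)] $Y$ has level $\beta(v_i)$ for $(S^i,\g^i)$ whenever $\beta\notin\Real\alpha_i$;
\item[(ii)] $Y\in\g^J_\beta$ whenever $\beta(v_J)=0$.
\end{itemize}
For such $Y$ and $X\in\g^i$, put $X\cdot Y=\pi^i(X)Y$ if $\beta\notin\Real\alpha_i$, and $X\cdot Y=[X,Y]\in\g^i$ otherwise.

\begin{lemma}\label{lemdeg}
{\rm(a)} The elements of $\g^i_{\alpha_i}$ have degree $\alpha_i$.

{\rm(b)} Let $Y$ have degree $\beta$, and let $i\in J$ and $X\in\g^i$. Then $X\cdot Y$ is the bracket in $\g^J$ if $\beta(v_J)=0$, and it equals $\pi^J(X)Y$ otherwise.

{\rm(c)} If $Y$ has degree $\beta$ and $X\in\g^j_{\alpha_j}$, then $X\cdot Y$ has degree $\beta+\alpha_j$.
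\end{lemma}

{\it Proof.} Parts (a) and (b) follow from \eqref{slice} and Lemma \ref{lemJ}. For (c), condition (ii) follows from (b). To check condition (i) for an index $i$, choose $J$ containing $i$ and $j$. If $\beta(v_J)=0$, then $X\cdot Y\in\g^J_{\beta+\alpha_j}$, and \eqref{slice} applies. Otherwise $X\cdot Y=\pi^J(X)Y$ lies in $E(\beta+\alpha_j)$ and has level $\beta(v_J)=(\beta+\alpha_j)(v_J)$ for $(S^J,\g^J)$. Then Lemma \ref{lemJ} applies. \qed

\medskip
Let $\hat\fa$ be the dual of the space of affine functions on $\N$. It contains $\N$ as an affine hyperplane and $\fa$ as the parallel linear hyperplane. Put
$$\g_{1}=\bigoplus_{i\in I}\g^i_{\alpha_i},\qquad \g_{-1}=\bigoplus_{i\in I}\g^i_{-\alpha_i},$$
and let $\hat\fa$ act on $\g^k_{\alpha_k}$ by $\alpha_k$. The zero root space $\g^i_0=\m^i\oplus\fa^i$ acts on each $\g^k_{\alpha_k}$ by the operation just defined, and $\m^i$ acts skew-symmetrically. Let $\m\subset\so(\g_1)$ be generated by the images of the $\m^i$, and put $\g_0=\m\oplus\hat\fa$. Let $\theta$ be $+1$ on $\m$ and $-1$ on $\hat\fa$. We let $\g_0$ act on $\g_{-1}$ by $[Z,\theta X]=\theta[\theta Z,X]$.

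For $J=\{i,j\}$ we have $\g^J_0=\g^i_0+\g^j_0$. By Lemma \ref{lemdeg}(b), the maps $\g^i_0\to\g_0$ and $\g^j_0\to\g_0$ combine to a homomorphism $\g^J_0\to\g_0$.

Define the bracket of $\g^i_{-\alpha_i}$ and $\g^j_{\alpha_j}$ to be zero for $i\neq j$. For $i=j$, define it to be the image in $\g_0$ of the bracket of $\g^i$. This bracket is $\g_0$-equivariant. Indeed, it suffices to check this for $\m^k$, and for $i=j$ it is then the Jacobi identity of $\g^J$ with $i,k\in J$. So $\g_{-1}\oplus\g_0\oplus\g_1$ is a local Lie algebra.

Let $\g=\bigoplus_{r\in\Z}\g_r$ be the minimal graded Lie algebra generated by this local part \cite{Kac}. Minimality implies that an element of $\g_r$, $r\geq2$, commuting with $\g_{-1}$ is zero. The involution $\theta$ extends to $\g$. We have
$$\g=\theta\n\oplus\g_0\oplus\n,\qquad \n=\bigoplus_{\beta\in Q_+}\n_\beta,$$
where the $\n_\beta$ are the finite-dimensional weight spaces of $\hat\fa$.

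\begin{proposition}\label{propiota}
There is an injective linear map $\iota:\n\to T$ that sends the $\n_\beta$ to mutually orthogonal spaces of vectors of degree $\beta$. Each $\g^J$ embeds in $\g$, the map $\iota$ is the given identification on $\n^J$, and
$$\iota[X,Y]=X\cdot\iota Y\qquad\text{for }X\in\g^i,\quad Y\in\n_\beta,\quad\beta\notin\Real\alpha_i.$$
\end{proposition}

{\it Proof.} A {\it word} of degree $\beta$ is a tensor $w=X_1\otimes\dots\otimes X_r$ with $X_a\in\g^{i_a}_{\alpha_{i_a}}$ and $\sum\alpha_{i_a}=\beta$. Put
$$b(w)=[X_1,[\dots,[X_{r-1},X_r]]]\in\n_\beta,\qquad e(w)=X_1\cdot(\dots(X_{r-1}\cdot X_r))\in T.$$
The vector $e(w)$ has degree $\beta$ by Lemma \ref{lemdeg}.

Let $Z$ belong to $\g^i_0$ or $\g^i_{-\alpha_i}$, let $X\in\g^j_{\alpha_j}$, and let $Y=e(w')$. Lemma \ref{lemdeg}(b), applied to a pair containing $i$ and $j$, gives
$$Z\cdot(X\cdot Y)=[Z,X]\cdot Y+X\cdot(Z\cdot Y).$$
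If $Z\cdot Y\in\g^i_0$, the last term means $[X,Z\cdot Y]$. By induction on the length, this identity writes $Z\cdot e(w)$ as $e(Zw)$ for an explicit combination $Zw$ of words; here $r\geq2$ if $Z\in\g^i_{-\alpha_i}$. The Jacobi identity in $\g$ gives $[Z,b(w)]=b(Zw)$ for the same combination.

We claim that a combination $w$ of words of degree $\beta$ satisfies $b(w)=0$ if and only if $e(w)=0$. This is clear for length one. For greater length, $b(w)=0$ if and only if $b(Zw)=0$ for all $Z\in\g_{-1}$, by minimality. The same criterion holds for $e$. Indeed, $e(w)$ is a sum of vectors $X\cdot e(w')$, and
\begin{equation}\label{adj}
\langle e(w),X\cdot e(w')\rangle=-\langle\theta X\cdot e(w),e(w')\rangle,
\end{equation}
since $\p^i$ acts by symmetric operators and $[\p^i,\p^i]$ by skew-symmetric ones. The claim follows by induction.

We set $\iota(b(w))=e(w)$. This map is injective on each $\n_\beta$. It intertwines the generators $\g^i_{\pm\alpha_i}$ of $\g^i$, and hence all of $\g^i$.

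If $\beta$ and $\gamma$ are not proportional, then $E(\beta)\perp E(\gamma)$. If they are distinct multiples of one $\alpha_i$, then $\iota\n_\beta\perp\iota\n_\gamma$ inside $\g^i$. If they are any other distinct proportional elements of $Q_+$, then $\beta(v_i)\neq\gamma(v_i)$ for all $i$. The space $\iota\n_\beta$ is spanned by vectors $X\cdot Y$ with $X\in\g^i$ and $Y$ of level $\beta(v_i)$, so \eqref{orth} gives $\iota\n_\beta\perp\iota\n_\gamma$.

Finally, on words with letters in $J$ the map $e$ is the iterated bracket of $\g^J$. So $\iota^{-1}|_{\n^J}$, its conjugate by $\theta$, and the homomorphism $\g^J_0\to\g_0$ form a linear map $\g^J\to\g$ that intertwines the adjoint actions of the generators. This map is a homomorphism, and it is non-zero on each simple ideal. \qed

\section{Proof of the main theorem}\label{secproof}

Let $\g=\fk\oplus\p$ be the eigenspace decomposition of $\theta$. We identify the affine hyperplane
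$$\{h+Y-\theta Y\mid h\in\N,\ Y\in\n\}\subset\p$$
with $V_0=\N+\iota(\n)\subset V$. The algebra $\fk$ acts on $V_0$ by affine vector fields.

Put $\n_J=\bigoplus_{\beta(v_J)>0}\n_\beta$, so that $V_0=(\N+T^J)\oplus\iota(\n_J)$. The subalgebra $\fk^J$ acts on the first summand as the Lie algebra of the slice group, and on the second by $\pi^J$. Since $S^J$ is bounded, \eqref{weight} shows that $\n_J$ is a sum of finite-dimensional $\g^J$-modules. Hence $\fk^J$ generates a group of isometries of the closure $V_1$ of $V_0$. We denote it again by $K^J$. Let $K^i$ be the subgroup belonging to $\fk\cap\g^i$, and let $\K$ be the group generated by all $K^i$.

\begin{proposition}\label{propdense}
The orbit $\K x$ is a dense subset of $M$, and $V_1=V$.
\end{proposition}

{\it Proof.} Call an isometry $g$ of $V_1$ {\it admissible} if the following conditions hold:
\begin{itemize}
\item[(1)] $y=gx\in M$, and $g|_\N$ is the parallel transport onto $y+\nu_yM$;
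\item[(2)] $gE_i=E_i(y)$ for all $i$;
\item[(3)] $gS^i_\xi=S^i_{g\xi}(y)\,g$ on $\iota(\n)\ominus E_i$, for all $i$ and all $\xi\in\fa\oplus E_i$.
\end{itemize}
In (2) and (3), $g$ stands for its linear part.

Every $k\in K^j$ is admissible. Given $i$, choose $J$ containing $i$ and $j$. The point $kx$ lies in the $J$-slice through $x$, so it has the same $v_J$ and $S^J$. Since $k$ acts on $\N+T^J$ as an element of the slice group, (1) and (2) hold, and so does (3) on $T^J\ominus E_i$. On $\iota(\n_J)$ we have $kS^J_\xi k^{-1}=S^J_{k\xi}$ for all $\xi\in\fa\oplus T^J$. Now \eqref{tube} gives (3) there.

Next, an admissible $g$ carries the construction of Section \ref{secLie} at $x$ to the construction at $y$, provided $\dot\alpha_1$ is given the same length at both points. Indeed, that construction can be read off from the $S^i$, as follows.
\begin{itemize}
\item The operators $S^i_H$, $H\in\fa$, determine the spaces $E(\beta)$. Since their dimensions are the same at $x$ and $y$, we get $gT^J=T^J(y)$.
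\item Let $J=\{i,j\}$ be a pair of neighbours. By \eqref{slice}, on each non-trivial irreducible summand of $T^J\ominus E_i$ the map $S^i|_{\p^i}$ is a positive multiple of a faithful representation of $\g^i$. This determines the triple product on $\p^i$ up to a factor.
\item The level of $\g^j_{\alpha_j}$ for $(S^i,\g^i)$ is $\alpha_j(v_i)$. So the factor for $i$ determines the factor for its neighbour $j$.
\end{itemize}
Thus $g$ preserves the algebras $\g^i$ and the operations $X\cdot Y$, and these define $\g$ and $\iota$. Therefore $V_1(y)=gV_1=V_1$ and $K^j(y)=gK^jg^{-1}$.

If $g$ is admissible and $k\in K^j$, then $gk=(gkg^{-1})g$. The first factor is admissible at $y$, so $gk$ is admissible. By induction all elements of $\K$ are admissible, and $\K x\subset M$. With each point $y=gx$, the orbit $\K x$ contains $K^j(y)y$, which is the curvature sphere of $E_j$ through $y$. By (H2), $\K x$ is dense in $M$. Hence $M\subset V_1$, and $V_1=V$ because $M$ is full. \qed

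\medskip
Let $L=\theta\n\oplus\m\oplus\fa\oplus\n$ be the subalgebra of $\g$ generated by $\g_{\pm1}$, with the grading $L=\bigoplus_r L_r$. It is infinite-dimensional by Proposition \ref{propdense}. Let $x_0\in\N$ be the point at which all $\alpha_i$ take the same value $\epsilon>0$. Then $\ad x_0=\epsilon r$ on $L_r$.

Recall that the {\it centroid} of a Lie algebra consists of the linear maps commuting with all $\ad X$. We use Mathieu's theorem \cite{Ma} in the following form. Let an infinite-dimensional $\Z$-graded complex Lie algebra have no non-trivial graded ideals, and let its components have bounded dimension. Then it is isomorphic to a twisted or untwisted loop algebra of a simple Lie algebra, to ${\rm Der}\,\Co[t]$, or to ${\rm Der}\,\Co[t,t^{-1}]$.

\begin{lemma}\label{lemcent}
The algebra $L$ has no non-trivial graded ideals. Its centroid contains an invertible homogeneous element of positive degree.
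\end{lemma}

{\it Proof.} By minimality, and because $\g_0$ acts faithfully on $\g_1$, a non-zero graded ideal meets $\g_1$ or $\g_{-1}$. The $\dot\alpha_i$ are distinct, so the ideal meets some $\g^i$ and therefore contains it. It then contains $\g^{\{i,j\}}$ for all neighbours $j$ of $i$. By connectedness it is $L$.

The algebra $\g$ is a sum of finite-dimensional $\g^i$-modules for each $i$. So its $\hat\fa$-weights and their multiplicities are $W$-invariant. If $\n_\beta\neq0$ and $\dot\beta\neq0$, then $\beta=0$ is a focal hyperplane. Hence $\beta$ is $W$-conjugate to some $\alpha_i$ or $2\alpha_i$. Consequently $\dot\beta$ takes finitely many values, and the dimensions of these $\n_\beta$ are bounded. If $\dot\beta=0$, then $\n_\beta=\sum_i[\g^i_{\alpha_i},\n_{\beta-\alpha_i}]$ also has bounded dimension. Since $\beta$ is determined by $\dot\beta$ and $\beta(x_0)$, the dimensions of the $L_r$ are bounded.

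The complexification $L\otimes\Co$ either has no non-trivial graded ideals or is a sum of two conjugate ideals with this property. Each such ideal contains all the $\fa$-weights $\dot\alpha_i$. So $\fa\otimes\Co$ projects injectively into it, giving an abelian subalgebra of dimension $\ell\geq2$. Commuting vector fields in one variable are proportional. By Mathieu's theorem, each of these ideals is therefore a loop algebra.

Hence the centroid of $L$ is infinite-dimensional. Its elements are determined by their values on $\g_{\pm1}$. So the centroid is graded, and its part of degree zero is finite-dimensional. Thus it contains a non-zero homogeneous element of non-zero degree. This element is invertible, since its kernel and image are graded ideals. \qed

\medskip
{\bf Proof of Theorem \ref{main}.} Let $z$ be a non-zero homogeneous element of the centroid of least positive degree $m$. The quotient $\fs=L/(z-1)L$ is a finite-dimensional $\Z/m$-graded Lie algebra, and $L_r\cong\fs_{\bar r}$. Let $\kappa$ be its Killing form, and write $\bar X$ for the image of $X$ in $\fs$. Define an invariant symmetric form on $L$ by $(L_r,L_{r'})=0$ for $r+r'\neq0$ and
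$$(X,Y)=\kappa(\bar X,\bar Y)=\sum_{q=N+1}^{N+m}\tr\big(\ad X\ad Y|_{L_q}\big),\qquad X\in L_r,\quad Y\in L_{-r}.$$
The integer $N$ is arbitrary.

Give $\n$ the inner product induced by $\iota$. By \eqref{adj}, $(\ad X)^t=-\ad\theta X$ on $L_q$ for large $q$. This holds for the generators, and hence for each homogeneous $X\in L$. Since $L$ has no centre, the trace formula with large $N$ shows that $-(X,\theta Y)$ is an inner product on $L$.

The adjoint of $z$ for this inner product is $\theta z\theta$. So $z\theta z\theta$ is a positive self-adjoint element of the centroid of degree zero. Its eigenspaces are graded ideals, so it is a positive scalar. After rescaling $z$, we have $\theta z\theta=z^{-1}$. Now $\theta$ descends to $\fs$, and $-\kappa(\cdot,\theta\,\cdot)$ is positive definite. Thus $\fs$ is semisimple and $\theta$ is a Cartan involution. Homogeneous elements of the centroid of $\fs$ lift to $L$. By the minimality of $m$, the centroid of $\fs$ is therefore a field, and $\fs$ is simple.

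We compare the metrics. For a pair $J$ of neighbours, $(\cdot,\cdot)$ is a $K^J$-invariant inner product on $\p^J$, so it is a multiple of the metric of $V$. By connectedness the factor is the same for all such $J$. For non-neighbours, $\fa^i$ and $\fa^j$ are orthogonal for both metrics. So the two metrics are proportional on $\fa$ and on $\iota(\g_1)$. Both satisfy \eqref{adj}, and different degrees are orthogonal for both. By induction they are proportional on all of $\p\cap L=\fa\oplus\iota(\n)$.

Let $\fu\subset\fs\otimes\Co$ be the compact real form defined by $\theta$. Let $\rho_0$ be the complex-linear extension of $\theta$, and let $\phi$ act on $\fs_{\bar r}$ by $\exp(2\pi\sqrt{-1}\,r/m)$. Both automorphisms preserve $\fu$, and $\rho_0\phi\rho_0=\phi^{-1}$. So $\rho_1=\phi\rho_0$ is an involution.

Regard $X\in L_r$ as the function $s\mapsto\bar X\exp(\sqrt{-1}\,rs)$. Then $\fk$ and $\sqrt{-1}(\p\cap L)$ become the spaces of $\fu$-valued trigonometric polynomials with
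$$u(s+2\pi/m)=\phi u(s),\qquad u(-s)=\pm\rho_0u(s).$$
The sign is $+$ for $\fk$ and $-$ for the second space. These functions also satisfy $u(2\pi/m-s)=\pm\rho_1u(s)$. Restrict them to $[0,\pi/m]$. Extension by reflections and Fourier expansion give two density statements.
\begin{itemize}
\item The space $\sqrt{-1}(\p\cap L)$ is dense in $L^2([0,\pi/m],\fu)$, and its metric is a multiple of the $L^2$-metric defined by $-\kappa$.
\item The algebra $\fk$ is dense in the algebra of $H^1$-paths $k$ such that $k(0)$ is fixed by $\rho_0$ and $k(\pi/m)$ is fixed by $\rho_1$.
\end{itemize}

For a suitable multiple of $-\kappa$, the map $x_0+w\mapsto u=\sqrt{-1}\,w/\epsilon$ therefore extends to an isometry $V\to L^2([0,\pi/m],\fu)$. Since $[k,x_0]=\sqrt{-1}\,\epsilon k'$, an element $k\in\fk$ acts by $u\mapsto[k,u]-k'$. After rescaling the interval to $[0,1]$, this is the infinitesimal action of the group $\G$ of Example \ref{ex}, where $U$ is the simply connected group with Lie algebra $\fu$. In particular, $\K$ acts by elements of $\G$.

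The orbit $\G x$ is closed and contains $\K x$. By Proposition \ref{propdense}, $M\subset\G x$. The tangent space of $\G x$ at $x$ is the closure of $[\fk,x]=\iota(\n)$, which is $T_xM$. So $M$ and $\G x$ have the same finite codimension. Hence $M$ is open and closed in the connected manifold $\G x$, and $M=\G x$.

Finally, the connected group $\G$ preserves each curvature distribution and its curvature normal, and these normals span $\fa$. So the isotropy group of $x$ acts trivially on $\fa$, and the orbit is principal. Since $\fs$ is simple, $\fu$ is simple or a sum of two isomorphic simple ideals. \qed

\end{document}
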